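\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{hyperref}

\newenvironment{proof}{\noindent{\bf Proof: }}{\ $\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\mm}{\mathcal{M}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\lev}{\mathrm{lev}}

\begin{document}

\title{A Lindstr\"om Theorem beyond first order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
First order logic satisfies the Compactness Theorem, the Completeness Theorem and the Interpolation Theorem, and it is maximal with compactness and the L\"owenheim-Skolem property. We show that if there is a measurable cardinal $\kappa$, then a proper extension of first order logic by countably many generalized quantifiers has all four features. Compactness holds for theories of size $<\kappa$. The L\"owenheim-Skolem property now says that every consistent countable theory has a model which is countably generated over a fixed linear order of indiscernibles. Maximality comes from a separation theorem which applies also to logics without negation.
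\end{abstract}

\section{Introduction}

The question behind this paper is whether there is a second logic that behaves like first order logic. By Lindstr\"om's Theorem \cite{Lin}, no regular proper extension of first order logic satisfies both the Compactness Theorem\footnote{As in \cite{SV}, this means compactness for countable theories, unless a larger cardinal is mentioned. A logic is \emph{regular} if it is closed under Boolean operations, first order quantifiers, relativization and substitution; see \cite[Chapter II]{BF}.} and the Downward L\"owenheim-Skolem Theorem. One would like to relax a hypothesis and find a new maximal logic. One would also like this logic to have a finitary syntax, a Completeness Theorem, and Craig's Interpolation Theorem.

Shelah and V\"a\"an\"anen have tried two relaxations. In \cite{SV05} they replace $\aleph_0$ by a weakly compact cardinal, and in \cite{SV} they give up negation. In both cases they find that there is no strongest logic. Shelah's infinitary logic $L^1_\kappa$ \cite{Sh797} has a Lindstr\"om Theorem and interpolation, but it is not compact. The logic $L(Q_1)$ \cite{Kei} and cofinality logic \cite{Sh43} are compact and axiomatizable, but they fail interpolation, as do the other familiar logics with generalized quantifiers (see \cite{Fef,Vaa,VV}). The closest earlier result is due to Hodges and Shelah \cite{HS}. Addressing a question of Feferman, they proved from two strongly compact cardinals $\kappa<\lambda$ that an infinitary logic extending $L(Q_\kappa)$ satisfies compactness and interpolation. Here $Q_\kappa$ is the quantifier ``there are at least $\kappa$ many''.

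Two questions suggest themselves.
\medskip

\noindent{\bf Question 1:} Is some proper extension of first order logic maximal among the regular logics that satisfy the Compactness Theorem and a form of the Downward L\"owenheim-Skolem Theorem?
\medskip

\noindent{\bf Question 2:} Does some proper extension of first order logic by generalized quantifiers satisfy the Compactness Theorem, the Completeness Theorem and the Interpolation Theorem?
\medskip

From one measurable cardinal we answer both questions positively, with the same logic. The appropriate L\"owenheim-Skolem property bounds the number of functions needed to generate a model from indiscernibles. Let $J$ be a linear order. We call $\mm$ a \emph{$J$-model} if there are countably many functions $f:[J]^{n_f}\to M$, $n_f<\omega$, whose ranges cover $M$, such that the truth of an atomic formula at $f_1(s_1),\ldots,f_k(s_k)$ depends only on $f_1,\ldots,f_k$ and the relative position of $s_1,\ldots,s_k$ in $J$. Ehrenfeucht-Mostowski models \cite{EM} over $J$ with countably many Skolem functions are $J$-models. A logic satisfies $\mathrm{LS}(J)$ if every countable theory which has a model has a $J$-model. For countable $J$ the $J$-models are just the countable structures, so $\mathrm{LS}(J)$ is then the usual Downward L\"owenheim-Skolem Theorem for countable theories.

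\begin{theorem}\label{main}
Suppose $U$ is a normal measure on a measurable cardinal $\kappa$. There are a linear order $J$ of size $\kappa$ and a regular logic $L^U$ such that:
\begin{enumerate}
\item $L^U$ is an extension of first order logic by countably many Lindstr\"om quantifiers, among them $Q_\kappa$.
\item $L^U$ satisfies $\mathrm{LS}(J)$, and the Compactness Theorem for all theories of size $<\kappa$.
\item The set of valid sentences of $L^U$ is recursively enumerable, and depends neither on $\kappa$ nor on $U$.
\item $L^U$ satisfies the Interpolation Theorem.
\item No regular proper extension of $L^U$ satisfies both the Compactness Theorem and $\mathrm{LS}(J)$.
\end{enumerate}
\end{theorem}

Thus the conjunction of compactness and interpolation, obtained in \cite{HS}, needs only one measurable cardinal. The main novelty is in (1), (3) and (5). We know of no published proper extension of first order logic which is both axiomatizable and satisfies interpolation. The theorem has limits. The logic $L^U$ agrees with first order logic on structures of size $<\kappa$, and it is not fully compact. We do not obtain an example in ZFC. Indeed, (1) and (2) for our order $J$ already imply that $\kappa$ is inaccessible (Proposition~\ref{inacc}).

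The idea is to attach to each structure $\mm$ a many-sorted structure $\widehat\mm$ made of iterated ultrapowers of $\mm$. The sentences of $L^U$ are the first order sentences about $\widehat\mm$. In the other direction, a model $\A$ of certain first order axioms yields a $J$-model $\A(J)$ with $\A\preccurlyeq\widehat{\A(J)}$. Both constructions commute with reducts, so $L^U$ inherits compactness, completeness and interpolation from first order logic. The work lies in choosing the linear orders along which the ultrapowers are iterated.

Iterated ultrapowers go back to Gaifman and Kunen \cite{Gai,Kun}. The functors on linear orders that we use are Girard's flowers \cite{Gir}, without the requirement of well-foundedness. That iterating a normal measure produces a flower is known; see \cite[Example 4.6]{Jeon}. The last step in the proof of (5) follows Lindstr\"om's argument, in the separation form used for logics without negation in \cite{GV}.
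\medskip

\noindent{\bf Notation:} Vocabularies $\tau$ are relational, functions and constants being replaced by their graphs. Every sentence of an abstract logic is assumed to have a countable vocabulary. The universes of $\mm$ and $\mn$ are $M$ and $N$. We write $n=\{0,\ldots,n-1\}$, and identify an element of $[I]^n$ with its increasing enumeration. ``Increasing'' means strictly increasing. Two sequences $(s_1,\ldots,s_k)$ and $(s'_1,\ldots,s'_k)$ of finite sets have the same \emph{relative position} if an order isomorphism between their unions maps each $s_i$ onto $s'_i$. Two structures are \emph{partially isomorphic} if there is a back-and-forth system between them. For finite $r\subseteq\Q$, $G_r$ is the group of automorphisms of $(\Q,<)$ which fix $r$ pointwise.

\section{Towers}

\begin{definition}
A \emph{$\tau$-tower} $\A$ consists of a $\tau$-structure $\A(n)$ for each $n<\omega$ and an embedding $\A(e):\A(n)\to\A(m)$ for each increasing $e:n\to m$, such that identities and compositions are preserved. We regard $\A$ as a many-sorted structure. Its vocabulary $\hat\tau$ has a sort for each $n$, a copy of $\tau$ on each sort, and a function symbol for each $e$.
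\end{definition}

We allow $\A(n)$ to be empty, except in models of first order theories. The size $|\A|$ is the total number of elements.

For a finite linear order $s$ we put $\A(s)=\A(|s|)$. For any linear order $I$ we let $\A(I)$ be the direct limit of the $\A(s)$, $s\subseteq I$ finite. If $I\subseteq I'$, we regard $\A(I)$ as a substructure of $\A(I')$. For $a\in\A(n)$ and $s\in[I]^n$, the copy of $a$ in $\A(s)\subseteq\A(I)$ is denoted $a[s]$. The operation $\A\mapsto\A(I)$ commutes with reducts and with relativization to a unary predicate. If $H$ is a tower of linear orders, then $\A\circ H$ is the tower $n\mapsto\A(H(n))$. It satisfies $(\A\circ H)(I)=\A(H(I))$.

\begin{example}\label{jm}
For infinite $J$, the $J$-models are, up to isomorphism, the non-empty structures $\A(J)$ with $\A$ a countable tower. In one direction use the functions $s\mapsto a[s]$. In the other, the substructures $\{f(s):s\subseteq u,\ f\mbox{ one of the given functions}\}$, for finite $u\subseteq J$, form a tower.
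\end{example}

From now on $U$ is a fixed normal measure on $\kappa>\omega$. Let $U^n$ be the filter on $[\kappa]^n$ generated by the sets $[X]^n$, $X\in U$. By Rowbottom's Theorem (see \cite{Kan}), $U^n$ is a $\kappa$-complete ultrafilter. It is the $n$-th Fubini power of $U$, so $Y\in U^{n+m}$ if and only if for almost all $\alpha\in[\kappa]^n$, for almost all $\beta\in[\kappa]^m$, $\alpha\cup\beta\in Y$.

\begin{definition}
$\Ult(\mm)$ is the tower whose $n$-th structure is the ultrapower of $\mm$ by $U^n$, and in which $e:n\to m$ sends the class of $f$ to the class of $\alpha\mapsto f(\alpha\circ e)$. We write $\mm^I$ for $\Ult(\mm)(I)$, and $f[s]$ for its elements. Thus $\mm^\emptyset=\mm$. The tower $\Ult(\kappa,<)$ of linear orders is denoted $K$.
\end{definition}

We also apply this definition, sort by sort, to many-sorted $\mm$.

\begin{lemma}\label{ult}
\begin{enumerate}
\item For first order $\phi$, $\mm^I\models\phi(f_1[s],\ldots,f_k[s])$ if and only if $\mm\models\phi(f_1(\alpha),\ldots,f_k(\alpha))$ for almost all $\alpha$. Hence $\mm\preccurlyeq\mn$ and $I\subseteq I'$ imply $\mm^I\preccurlyeq\mn^{I'}$.
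\item If $|I'|<\kappa$, then $\mm^{I+I'}\cong(\mm^{I'})^I$.
\item If $\A$ is a tower and $|\A|<\kappa$, then $\A(\kappa)^I\cong\A(K(I))$.
\end{enumerate}
These isomorphisms commute with the maps induced by embeddings of $I$ and of $I'$.
\end{lemma}

\begin{proof}
Part 1 is \L o\'s's Lemma together with the theorem on elementary directed unions. In parts 2 and 3 we may assume that $I$ is finite, as both sides commute with directed unions in $I$.

For finite $I'$, part 2 is the Fubini property. For infinite $I'$, $\kappa$-completeness shows that a function into $\mm^{I'}$ takes almost all of its values in $\mm^s$ for a single finite $s\subseteq I'$.

For part 3, let $a\in\A(k)$ and let $g_1,\ldots,g_k$ represent an increasing sequence $u$ in $K(I)$. Send $a[u]$ to the class of $\alpha\mapsto a[\{g_1(\alpha),\ldots,g_k(\alpha)\}]$. Finitely many elements of $K(I)$ are ordered in the same way as their values at almost all $\alpha$. So the map is well defined and is an embedding. Any function into $\A(\kappa)$ can be written as $\alpha\mapsto a_\alpha[s_\alpha]$, and $a_\alpha$ is almost everywhere constant because $|\A|<\kappa$. So the map is onto.
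\end{proof}

\section{Flowers}

\begin{definition}
A \emph{flower} is a tower $D$ of linear orders with distinguished elements $t\in D(n)$, called \emph{terms} of \emph{arity} $n$, such that the following hold for every linear order $I$:
\begin{description}
\item[(F1)] Each $x\in D(I)$ is $t[s]$ for a unique term $t$ and a unique $s$. We write $\supp(x)=s$ and $\lev(x)=\max s$, where $\max\emptyset=-\infty$.
\item[(F2)] If $s\le s'$ coordinatewise, then $t[s]\le t[s']$.
\item[(F3)] If $\lev(x)<\lev(y)$, then $x<y$.
\end{description}
\end{definition}

Any set of terms determines a \emph{subflower}. A flower is \emph{finite} if it has finitely many terms. An \emph{embedding} of $D$ into $D'$ is an arity preserving map of terms which induces order embeddings $D(I)\to D'(I)$. Terms of arity $0$ are \emph{constants}, and $D^+$ is the subflower of the other terms. By (F3), $D(I)=D(0)+D^+(I)$. A flower with a single term, which is unary, is isomorphic to the identity tower $I\mapsto I$.

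\begin{definition}
Let $r,s,u$ be subsets of a linear order. We say that $r$ \emph{screens $s$ from $u$} if for all $p\in s$ and $q\in u$ with $p\le q$ there is $m\in r$ with $p\le m\le q$. A flower $D$ is \emph{exact} if $D(r)$ screens $D(s)$ from $D(u)$ whenever $r,s,u$ are finite and $r$ screens $s$ from $u$. A flower is \emph{admissible} if it is finite, exact, and has a unary term.
\end{definition}

Each instance of these conditions involves finitely many points, so it suffices to check them for $I=\Q$. Note that if $r$ screens $s$ from $u$, then $s\cap u\subseteq r$. The flowers $S_n(I)=n+I$, $n<\omega$, are admissible.

\begin{lemma}\label{comp}
If $D$ and $H$ are exact flowers, then so is $D\circ H$. A flower $D$ is exact if and only if $D^+$ is.
\end{lemma}

\begin{proof}
An element of $D(H(I))$ has the form $t[v]$ with $v\subseteq H(I)$ finite. Its support is the union of the supports of the elements of $v$, and the terms of arity $n$ are the elements of $D(H(n))$ with support $n$. Raising the support raises every element of $v$, which gives (F2). If $\lev(t[v])<\lev(t'[v'])$, then some element of $v'$ lies above all of $v$, which gives (F3).

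Suppose $r$ screens $s$ from $u$, $v\subseteq H(s)$, $v'\subseteq H(u)$, and $t[v]\le t'[v']$. As $H$ is exact, some finite $w\subseteq H(r)$ screens $v$ from $v'$. As $D$ is exact, some element of $D(w)\subseteq D(H(r))$ lies between $t[v]$ and $t'[v']$.

For the last claim, note that $D^+(I)$ is a final segment of $D(I)$ and that the constants belong to every $D(r)$.
\end{proof}

\begin{lemma}\label{K}
$K$ is an exact flower with a unary term.
\end{lemma}

\begin{proof}
We work in $K(\Q)$.
\smallskip

\noindent\emph{Monotonicity.} We show $f[s]\le f[s']$ whenever $s\le s'$ coordinatewise. Moving one point at a time, the largest first, we may assume that $s$ and $s'$ differ only in the $i$-th coordinate. Suppose $f[s]>f[s']$. Then for some $X\in U$, increasing the $i$-th coordinate of a tuple from $X$ within $X$ always decreases $f$. Fix the other coordinates so that infinitely many elements of $X$ are available for the $i$-th. This gives an infinite descending sequence of ordinals.
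\smallskip

\noindent\emph{Exactness.} Suppose $r$ screens $s$ from $u$, and $x=f[s]\le g[u]=y$. We may assume $r\subseteq s\cap u$. In each of the intervals into which $r$ divides $\Q\setminus r$, the points of $s$ lie above those of $u$. So for every $\pi\in G_r$ there is $\rho\in G_u$ with $\pi p\le\rho p$ for all $p\in s$, and therefore $\pi x\le\rho x\le\rho y=y$.

The pairs $(\pi s,u)$, $\pi\in G_r$, have only finitely many relative positions. Hence there is $X\in U$ such that $f(\alpha)\le g(\beta)$ for all increasing maps $\alpha:s\to X$ and $\beta:u\to X$ which agree on $r$. For increasing $\gamma:r\to\kappa$ let
$$h(\gamma)=\min\{g(\beta):\ \beta:u\to X\mbox{ is increasing and extends }\gamma\},$$
where $\min\emptyset=0$. For every increasing $\delta:s\cup u\to X$ we have $f(\delta\restriction s)\le h(\delta\restriction r)\le g(\delta\restriction u)$. Thus $x\le h[r]\le y$.
\smallskip

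\noindent\emph{Supports.} Suppose $x=f[s]=g[u]$ and $p\in s\setminus u$. Let $s'$ result from moving $p$ slightly up. Then $f[s']=g[u]=x$, and $s\setminus\{p\}$ screens $s'$ from $s$. So $x\in K(s\setminus\{p\})$ by the previous step. It follows that there is a least $s$ with $x\in K(s)$. We obtain (F1) by taking as terms of arity $n$ the elements of $K(n)$ which lie in no $K(s)$ with $s\subsetneq n$. The identity function on $\kappa$ gives a unary term.
\smallskip

\noindent\emph{Levels.} Suppose $\lev(x)<\lev(y)=m$. Write $x=f[s]$ and $y=g[s\cup\{m\}]$ with $s$ below $m$. If $y\le x$, then for almost all $\alpha$ the function $g(\alpha,\cdot)$ is almost everywhere bounded by $f(\alpha)$, hence almost everywhere constant. Then $y\in K(s)$, contrary to $m\in\supp(y)$.
\end{proof}

We now define the flower on which our logic is based. Fix a countable dense linear order without endpoints, whose elements we call \emph{labels}. Fix also a dense and codense set of labels, called \emph{stops}.

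\begin{definition}
$F(I)$ is the lexicographically ordered set of all sequences
$$(i_0,q_0,i_1,q_1,\ldots,i_k,q_k),\qquad k<\omega,$$
where $i_j\in I$, $i_j\le i_0$, the $q_j$ are labels, and $q_j$ is a stop if and only if $j=k$. We put $J=F(\kappa)$.
\end{definition}

No such sequence is a proper initial segment of another. Clearly $F$ is a countable flower without constants, the support of the displayed sequence being $\{i_0,\ldots,i_k\}$. For $I\ne\emptyset$ the order $F(I)$ is dense without endpoints.

\begin{lemma}\label{F}
Every finite subflower of $F$ is contained in an admissible one. In particular, $F$ is exact.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a finite non-empty set of labels whose least and greatest elements are stops, and which has a stop between any two non-stops. Let $H$ consist of the sequences with labels in $\Lambda$ and with $k$ at most a fixed bound. It suffices to show that $H$ is exact.

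Suppose $r$ screens $s$ from $u$, $x\in H(s)$, $y\in H(u)$ and $x\le y$. Let $w$ be the longest common initial segment of $x$ and $y$. The points of $I$ in $w$ belong to $r$. So if $x=y$, we are done. If $x$ and $y$ first differ at labels $q<q'$, extend $w$ by a stop in $\Lambda\cap[q,q']$. If they first differ at points $i<i'$, choose $m\in r$ with $i\le m\le i'$. Then extend $w$ by $(m,\max\Lambda)$ if $m<i'$, and by $(m,\min\Lambda)$ if $m=i'$. In each case we get $z\in H(r)$ with $x\le z\le y$.
\end{proof}

\begin{definition}
A flower $D$ is \emph{rich} if it is exact, has a unary term, has no constants, and satisfies:
\begin{description}
\item[(R)] If $A\subseteq D$ is a finite subflower, $z\in D(\Q)$ and $p\le\lev(z)$, then there are $z^-<z<z^+$, both with support $\supp(z)\cup\{p\}$, such that $[z^-,z^+]\cap A(\Q)\subseteq\{z\}$.
\end{description}
\end{definition}

\begin{lemma}\label{rich}
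If $H$ is an exact flower with a unary term, then $(F\circ H)^+$ is rich. In particular, $F$ is rich.
\end{lemma}

\begin{proof}
By Lemmas~\ref{comp} and~\ref{F} only (R) needs proof. Let $t$ be a unary term of $H$, and let $z=(h_0,q_0,\ldots,h_k,q_k)$ with $h_j\in H(\Q)$. Then $\lev(z)=\lev(h_0)$. Put $h=h_0$ if $p=\lev(z)$, and $h=t[\{p\}]$ otherwise. In both cases $h\le h_0$.

Only finitely many labels occur in $A$. Choose non-stops $q^-<q_k<q^+$ so that none of these labels, other than $q_k$, lies in $[q^-,q^+]$. Let
$$z^\pm=(h_0,q_0,\ldots,h_k,q^\pm,h,q_k).$$
An element of $[z^-,z^+]$ begins with $(h_0,q_0,\ldots,h_k,q)$ for some $q\in[q^-,q^+]$. If it is in $A(\Q)$, then $q$ is the stop $q_k$, so the element is $z$.
\end{proof}

The next lemma is the combinatorial core of the paper. Together with Lemma~\ref{rich} it says that $F$ absorbs exact flowers, up to back-and-forth equivalence and constants.

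\begin{lemma}[Extension Lemma]\label{ext}
Suppose $D$ and $D'$ are rich, $A\subseteq D$ is finite, and $t$ is a term of $D$. Every embedding $\sigma:A\to D'$ extends to a finite subflower of $D$ containing $t$.
\end{lemma}

\begin{proof}
If $A$ is empty, we first map a unary term to a unary term. So we may assume that $A(\Q)$ has elements of every level in $\Q$. We use induction on the arity $n$ of $t$. Let $b=t[s]\in D(\Q)$.

For $p\in s$ choose $p<p^*<p^+$ below the next point of $s$, and let $b_p$ be $b$ with $p$ replaced by $p^+$. Consider distinct $p,q\in s$, named so that $b_p\le b_q$. The set $(s\setminus\{p,q\})\cup\{q^*\}$ screens $\supp(b_p)$ from $\supp(b_q)$. Indeed, the only pairs to be checked are $(q,q^+)$, $(p^+,q^+)$ if $p<q$, and $(q,p)$ if $q<p$, and $q^*$ serves for each. By exactness there is $y$, with support of size $<n$, such that
\begin{equation}\label{move}
b<b_p\le y<b_q.
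\end{equation}
By the induction hypothesis we may extend $\sigma$ so that $A$ contains the terms of all these $y$. If now $t\in A$, we are done. Otherwise let
$$c=\{a\in A(\Q):a<b\}.$$
This is a non-empty proper initial segment of $A(\Q)$, invariant under $G_s$. There is a least finite set $r$ such that $c$ is invariant under $G_r$.\footnote{This is the familiar existence of least supports over $\Q$. Suppose $c$ is invariant under $G_r$ and $G_{r'}$, and $p\in r\setminus r'$. For $\pi\in G_{r\setminus\{p\}}$ the set $\pi c$ depends only on $\pi p$. By invariance under $G_{r'}$ it is the same at $p$ and at a point slightly above $p$. As $G_{r\setminus\{p\}}$ is transitive on increasing pairs from the orbit of $p$, it is constant. So $c$ is invariant under $G_{r\setminus\{p\}}$.} Thus $r\subseteq s$, and $\pi c=c$ implies $\pi\in G_r$. By (\ref{move}), moving $q$ alone changes $c$, so $q\in r$. This applies to one of any two points of $s$, so $|s\setminus r|\le1$. By (F3), moving $\max s$ changes $c$, so $\max r=\max s$.

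The set $A(\Q)$ has finitely many $G_r$-orbits. Let $O\subseteq c$ and $O'\subseteq A(\Q)\setminus c$ be orbits. Choose $x\in O$ and $x'\in O'$ so that, in each interval of $\Q\setminus r$, the support of $x$ lies above that of $x'$. Then $r$ screens $\supp(x)$ from $\supp(x')$. So there is $z_{O,O'}\in D'(r)$ with $\sigma x\le z_{O,O'}\le\sigma x'$. As $G_r$ fixes this element, $\sigma O\le z_{O,O'}\le\sigma O'$. Let $z=\max_O\min_{O'}z_{O,O'}$. Then $z\in D'(r)$ and
$$\sigma c\le z\le\sigma(A(\Q)\setminus c).$$
So $c$ is $\{a:\sigma a<z\}$ or $\{a:\sigma a\le z\}$. By the minimality of $r$, $\supp(z)=r$.

Apply (R) to $\sigma A$ and $z$, obtaining $z^\pm$ with support $s$. Let $b'=z^+$ if $z\in\sigma c$, and $b'=z^-$ otherwise. Then $b'=t'[s]$ for a term $t'\notin\sigma A$, and $\{a\in A(\Q):\sigma a<b'\}=c$.

We claim that $t\mapsto t'$ extends $\sigma$ to an embedding. Let $\pi$ be an automorphism of $\Q$. Both $\pi b$ and $\pi b'$ determine the initial segment $\pi c$ of $A(\Q)$. It remains to see that $\pi b$ compares with $b$ as $\pi b'$ does with $b'$. If $\pi c\ne c$, both comparisons are decided by the inclusion between $\pi c$ and $c$. If $\pi c=c$, then $\pi s$ and $s$ differ in at most one coordinate, and both comparisons are decided by (F1) and (F2).
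\end{proof}

\begin{corollary}\label{bf}
Let $D,D'$ be flowers such that $D^+$ and $D'^+$ are rich, and let $\A$ be any tower.
\begin{enumerate}
\item Suppose $D(0)$ and $D'(0)$ are both empty or both dense without endpoints. Then the isomorphisms between finite subflowers of $D$ and of $D'$ induce a back-and-forth system between $\A\circ D$ and $\A\circ D'$.
\item If $D\subseteq D'$ are rich, then $\A\circ D\preccurlyeq\A\circ D'$.
\item $D$ is the directed union of its admissible subflowers.
\end{enumerate}
\end{corollary}

\begin{proof}
The tower $\A\circ D$ is the directed union of the substructures $\A\circ A$ with $A\subseteq D$ finite. Constants lie below all other elements, so they can be matched separately. Thus part 1 follows from Lemma~\ref{ext}. In part 2 the identity map of each $\A\circ A$ belongs to the system.

For part 3, embed a given finite subflower of $D^+$ into $F$. By Lemma~\ref{F} the image lies in an admissible $H\subseteq F$. Extend the inverse map to an embedding of $H$ into $D^+$. By Lemma~\ref{comp} we may add any finitely many constants to its image.
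\end{proof}

\section{A new logic}

\begin{definition}
For a $\tau$-structure $\mm$ let $\widehat\mm=\Ult(\mm)\circ F$. Thus $\widehat\mm(n)=\mm^{F(n)}$ and $\widehat\mm(0)=\mm$. The \emph{formulas of $L^U$} of vocabulary $\tau$ are the first order $\hat\tau$-formulas whose free variables have sort $0$. For $\bar a$ in $M$ we define
$$\mm\models\phi(\bar a)\iff\widehat\mm\models\phi(\bar a).$$
\end{definition}

If $H$ is a finite flower, each $H(n)$ is a finite linear order, which we identify with its size. For a $\hat\tau$-formula $\phi$, let $\phi^H$ result from replacing each sort $n$ by $H(n)$ and each function symbol $e$ by $H(e)$, keeping distinct variables distinct. Then for every tower $\A$,
$$\A\circ H\models\phi(\bar a)\iff\A\models\phi^H(\bar a).$$
If $H\subseteq H'$ are finite flowers, the inclusions $H(n)\to H'(n)$ are function symbols of $\hat\tau$. We denote all of them by $\iota$.

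\begin{definition}
The first order $\hat\tau$-theory $\Ax(\tau)$ consists of the axioms for $\tau$-towers and the sentences
$$\forall\bar x\,(\phi^H(\bar x)\leftrightarrow\phi^{H'}(\iota\bar x)),$$
where $\phi(\bar x)$ is any $\hat\tau$-formula and $H\subseteq H'$ are admissible flowers.
\end{definition}

So $\A\models\Ax(\tau)$ means that $\A\circ H\preccurlyeq\A\circ H'$ for all admissible $H\subseteq H'$.

\begin{theorem}[Soundness]\label{sound}
$\widehat\mm\models\Ax(\tau)$ for every $\tau$-structure $\mm$.
\end{theorem}

\begin{proof}
Let $H\subseteq H'$ be admissible. Put $C=F(H(0))$ and $D=(F\circ H)^+$, and define $C',D'$ from $H'$ in the same way. Then $C\subseteq C'$, and $D\subseteq D'$ are countable rich flowers. Since $F(H(n))=C+D(n)$, Lemma~\ref{ult}(2) gives
\begin{equation}\label{split}
\widehat\mm\circ H\cong(\Ult(\mm)\circ D)^C,
\end{equation}
and likewise for $H'$, compatibly with the inclusions. By Corollary~\ref{bf}(2), $\Ult(\mm)\circ D\preccurlyeq\Ult(\mm)\circ D'$. Now apply Lemma~\ref{ult}(1).
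\end{proof}

\begin{proposition}\label{reg}
$L^U$ is a regular logic. It is equivalent to an extension of first order logic by countably many Lindstr\"om quantifiers.
\end{proposition}

\begin{proof}
The operation $\mm\mapsto\widehat\mm$ commutes with isomorphisms, renaming, reducts, and relativization to a unary predicate. Closure under Boolean operations and first order quantifiers is built into the definition.

For substitution, let $P$ be the relation defined in $\mm$ by $\phi(\bar x)\in L^U$. We must define the copy $P^{F(n)}$ of $P$ on sort $n$ in $\widehat\mm$, by a formula which does not depend on $\mm$. Take $H=S_n$ in (\ref{split}). Then $C=F(n)$, and $D$ is rich and contains $F$. Hence $(\widehat\mm)^{F(n)}\preccurlyeq\widehat\mm\circ S_n$, and both structures have $\mm^{F(n)}$ as their sort $0$. By Lemma~\ref{ult}(1),
$$\bar b\in P^{F(n)}\iff(\widehat\mm)^{F(n)}\models\phi(\bar b)\iff\widehat\mm\models\phi^{S_n}(\bar b).$$
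Variables of $\phi$ that serve as parameters are carried to sort $n$ by the function symbol $0\to n$.

For the last claim, take one quantifier for each sentence of $L^U$, up to renaming. By regularity, these quantifiers generate nothing beyond $L^U$.
\end{proof}

\begin{example}\label{Q}
\begin{enumerate}
\item By $\kappa$-completeness, $|P|\ge\kappa$ if and only if some element of sort $1$ satisfies $P$ and is not the image of an element of sort $0$. So $L^U$ contains $Q_\kappa$, and is a proper extension of first order logic.
\item Let $d_0,d_1:1\to2$ have the values $0$ and $1$. The sentence
$$\exists x\,(d_0x\ne d_1x\wedge R(d_0x,d_1x))$$
says that there are distinct $a_\alpha$, $\alpha<\kappa$, with $R(a_\alpha,a_\beta)$ whenever $\alpha<\beta$. Such a sequence itself represents a witness $x$. Conversely, if $x=f[s]$ is a witness, then $F(d_0)s$ lies entirely below $F(d_1)s$, and we apply $f$ to $\kappa$ consecutive blocks from a suitable set in $U$.
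\end{enumerate}
\end{example}

\section{The Compactness Theorem}

We first compute $\widehat\mm$ when $\mm=\A(J)$. Let $E=F\circ K\circ F$. By Lemmas~\ref{comp}, \ref{K}, \ref{F} and~\ref{rich}, $E$ is a flower and $E^+$ is rich. Also $E(0)=J$.

\begin{lemma}\label{compute}
Suppose $\A$ is a tower, $|\A|<\kappa$, and $\mm=\A(J)$ is non-empty. Then $\widehat\mm\cong\A\circ E$. Moreover, $\widehat\mm$ is partially isomorphic to $\A\circ F\circ S_1$.
\end{lemma}

\begin{proof}
We have $\mm=(\A\circ F)(\kappa)$ and $|\A\circ F|<\kappa$. By Lemma~\ref{ult}(3), $\mm^{F(n)}\cong(\A\circ F)(K(F(n)))$, compatibly with the maps of the towers. The second claim is Corollary~\ref{bf}(1) for the flowers $E$ and $F\circ S_1$.
\end{proof}

\begin{theorem}[Realization Theorem]\label{real}
If $\A\models\Ax(\tau)$ and $|\A|<\kappa$, then $\A$ embeds elementarily into $\widehat{\A(J)}$.
\end{theorem}

\begin{proof}
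By Corollary~\ref{bf}(3), $\A\circ E$ is the directed union of the towers $\A\circ H$ with $H\subseteq E$ admissible. The axioms say that this directed system is elementary. So $\A\circ H\preccurlyeq\A\circ E$ for every such $H$. If $H$ consists of one unary term, then $\A\circ H\cong\A$. Now use Lemma~\ref{compute}.
\end{proof}

\begin{corollary}\label{cpt}
\begin{enumerate}
\item {\rm (Compactness)} If $T$ is an $L^U$-theory of size $<\kappa$ and every finite subset of $T$ has a model, then $T$ has a model of size $\le\kappa$.
\item {\rm (L\"owenheim-Skolem)} $L^U$ satisfies $\mathrm{LS}(J)$.
\item {\rm (Completeness)} A sentence $\phi\in L^U$ of finite vocabulary $\tau$ is valid if and only if $\Ax(\tau)\vdash\phi$ in first order logic. So the valid sentences form a recursively enumerable set, independent of $\kappa$ and $U$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\tau$ be the vocabulary of $T$. By Theorem~\ref{sound} the first order theory $T\cup\Ax(\tau)$ is finitely satisfiable. So it has a model $\A$ of size at most $|T|+\aleph_0$, and $\A(J)\models T$ by Theorem~\ref{real}. If $T$ is countable, this is a $J$-model. The equivalence in part 3 follows from the same two theorems.

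It remains to see that $\Ax(\tau)$ can be enumerated effectively. A finite flower is given by a finite table, which lists the arities of the terms and the order between $t[s]$ and $t'[s']$ for each relative position of $(s,s')$. Let the arities be at most $k$. In the definition of exactness we may take $s$ and $u$ to be the supports of the two elements concerned, and then shrink $r$ to at most $k^2$ points. So whether a table describes an admissible flower can be checked over a linear order of size $3k+k^2$.
\end{proof}

\section{The Interpolation Theorem}

\begin{theorem}\label{craig}
Suppose $\phi,\psi\in L^U$ are sentences with vocabularies $\tau_1,\tau_2$, and $\phi\models\psi$. Then there is a sentence $\theta\in L^U$ of vocabulary $\tau_1\cap\tau_2$ such that $\phi\models\theta$ and $\theta\models\psi$.
\end{theorem}

\begin{proof}
Consider the first order theories
$$T_1=\Ax(\tau_1)\cup\{\phi\},\qquad T_2=\Ax(\tau_2)\cup\{\neg\psi\}.$$
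Suppose $T_1\cup T_2$ has a model $\A$, which we may take to be countable. It is a $(\tau_1\cup\tau_2)$-tower. It need not satisfy $\Ax(\tau_1\cup\tau_2)$, but we can still form $\mm=\A(J)$, and
$$\mm\restriction\tau_i=(\A\restriction\hat\tau_i)(J)\qquad(i=1,2).$$
Applying Theorem~\ref{real} to the two reducts separately, we get $\mm\models\phi\wedge\neg\psi$, a contradiction.

So $T_1\cup T_2$ is inconsistent. The common part of $\hat\tau_1$ and $\hat\tau_2$ is $\widehat{\tau_1\cap\tau_2}$, which includes all the sorts. By compactness and Craig's Theorem \cite{Cra} for first order logic, there is a sentence $\theta$ of this vocabulary with $T_1\vdash\theta$ and $T_2\vdash\neg\theta$. By Theorem~\ref{sound}, $\theta$ is as required.
\end{proof}

The interpolant can be found effectively, by searching for the two derivations. Beth's Definability Theorem follows in the usual way, and so does Robinson's Consistency Lemma for theories of size $<\kappa$.

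\section{Maximality}

Lindstr\"om's proof describes a back-and-forth system by means of new predicates. In our case the system lives on $\widehat\mm$, whereas predicates can be added only to $\mm$. We bridge this gap by showing that the tower over a rich enough structure can define the generators of its own ultrapowers.

For $i\in I$ let $c_i=\mathrm{id}[\{i\}]\in K(I)$. Then $i\mapsto c_i$ is increasing. For $X\subseteq\kappa$, we have $c_i\in X^I$ if and only if $X\in U$.

\begin{lemma}\label{crit}
An element $x\in K(I)$ is one of the $c_i$ if and only if $x\in C^I$ for every closed unbounded $C\subseteq\kappa$.
\end{lemma}

\begin{proof}
Closed unbounded sets belong to $U$, which gives one direction. Conversely, suppose $x=g[s]$ lies in every $C^I$, where $s=\supp(x)$. Then $s\ne\emptyset$. Let $i=\max s$. If $x<c_i$, then by normality $g$ is almost everywhere independent of its last argument, contrary to $i\in\supp(x)$. Let $C$ be the set of $\delta<\kappa$ closed under $g$. If $g(\alpha)>\max\alpha$, then $g(\alpha)\notin C$. As $x\in C^I$, we cannot have $x>c_i$ either.
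\end{proof}

Call a relation $Z\subseteq\widehat\mm(n_1)\times\cdots\times\widehat\mm(n_k)$ \emph{invariant} if membership of a tuple in $Z$ depends only on its first order type in $\widehat\mm$.

\begin{lemma}\label{def}
Suppose $\mm$ has a countable vocabulary, and countably many invariant relations on $\widehat\mm$ are given. Then $\mm$ is a relativized reduct of a structure $\mn$, of countable vocabulary, such that each of the given relations is first order definable in $\widehat\mn$ without parameters.
\end{lemma}

\begin{proof}
Let $\lambda$ be a large regular cardinal. We start with $\mn=(H_\lambda,\in)$, expanded by predicates for $\{\kappa\}$, for $M$, and for the relations of $\mm$. Elements of $N$ are identified with their images in every sort of $\widehat\mn$.

By Lemma~\ref{crit}, the subset $\{c_i:i\in F(n)\}$ of sort $n$ is definable in $\widehat\mn$. For finite $s\subseteq F(n)$, there is an element $c_s$ of $\widehat\mn(n)$ whose members are the $c_i$, $i\in s$. By $\kappa$-completeness $\widehat\mn(n)$ has no new hereditarily finite sets, so the sets it regards as finite are finite. Hence the collection of all the $c_s$ is definable. For $f:[\kappa]^{|s|}\to M$ we have $f\in N$, and $f[s]$ is the value $f(c_s)$ as computed in $\widehat\mn(n)$.

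Fix one of the given relations $Z$, with sorts $n_1,\ldots,n_k$, and let $m=2\max_jn_j$. Let $\bar s=(s_1,\ldots,s_k)$ with $s_j\subseteq F(n_j)$ finite. The \emph{pattern} of $\bar s$ is the relative position, in $F(m)$, of the finitely many sets
$$F(e)s_j\qquad(1\le j\le k,\ e:n_j\to m\mbox{ increasing}).$$
We code it by a hereditarily finite set. The function symbol $e$ maps $c_{s_j}$ to $c_{F(e)s_j}$, so the pattern is a definable function of $(c_{s_1},\ldots,c_{s_k})$ in $\widehat\mn$.
\medskip

\noindent{\bf Claim:} If $\bar s$ and $\bar s'$ have the same pattern and $f_j:[\kappa]^{|s_j|}\to M$, then the tuples $(f_j[s_j])_j$ and $(f_j[s'_j])_j$ have the same type in $\widehat\mm$.
\medskip

Let $A$ and $A'$ be the finite subflowers of $F$ formed by the terms occurring in $\bar s$ and in $\bar s'$. For $x\in s_j$ let $x'$ be the corresponding element of $s'_j$. For each increasing $e:n_j\to\Q$, send $F(e)x$ to $F(e)x'$. The ranges of two such maps $e$ have together at most $m$ points. So equality of the patterns makes this a well defined order isomorphism $A(\Q)\to A'(\Q)$. It commutes with automorphisms of $\Q$. The stabilizer of an element with support $r$ is $G_r$, so it also preserves supports. Hence it comes from an isomorphism $A\to A'$ which takes each $s_j$ to $s'_j$. The Claim follows from Corollary~\ref{bf}(1).

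Thus whether $(f_j[s_j])_j\in Z$ depends only on $\bar f$ and the pattern $p$ of $\bar s$. Add to $\mn$ a predicate $P_Z$ for the set of pairs $(\bar f,p)$ for which it holds. Now $\bar x\in Z$ if and only if there are $(\bar f,p)\in P_Z$ in sort $0$ and $c_{s_1},\ldots,c_{s_k}$ with pattern $p$ such that $x_j=f_j(c_{s_j})$ for all $j$. This is a first order condition in $\widehat\mn$.
\end{proof}

\begin{theorem}[Separation Theorem]\label{sep}
Let $L$ be an abstract logic which contains $L^U$ and is closed under relativization, but not necessarily under negation. Suppose $L$ satisfies the Compactness Theorem and $\mathrm{LS}(J)$. If $\phi_0,\phi_1\in L$ are sentences of a countable vocabulary $\tau$ with no common model, then there is a $\tau$-sentence $\theta\in L^U$ such that $\phi_0\models\theta$ and $\phi_1\models\neg\theta$.
\end{theorem}

\begin{proof}
Suppose there is no such $\theta$. List the $\tau$-sentences of $L^U$ as $\theta_0,\theta_1,\ldots$. For each $k$, some assignment of truth values to $\theta_0,\ldots,\theta_k$ occurs both in a model of $\phi_0$ and in a model of $\phi_1$. Otherwise the disjunction of the assignments occurring in models of $\phi_0$ would serve as $\theta$. By K\"onig's Lemma and compactness there are $\mm_0\models\phi_0$ and $\mm_1\models\phi_1$ with $\widehat{\mm_0}\equiv\widehat{\mm_1}$.

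Let $\mm$ be the disjoint union of $\mm_0$, $\mm_1$ and $(\omega,<)$, with new predicates for the three parts. For each finite sequence $\bar n$ of sorts, list the $\hat\tau$-formulas in a fixed tuple of variables of these sorts. Let $Z_{\bar n}(k,\bar a,\bar b)$ mean that $k\in\omega$, that $\bar a$ and $\bar b$ are tuples of sorts $\bar n$ from $\widehat{\mm_0}$ and $\widehat{\mm_1}$ respectively, and that they agree on the first $k$ formulas of the list. These are invariant relations on $\widehat\mm$. Let $\mn$ be given by Lemma~\ref{def}.

Let $T$ consist of
\begin{itemize}
\item the $L^U$-theory of $\mn$,
\item the relativizations of $\phi_0$ and $\phi_1$ to their parts, and
\item sentences saying that a new predicate holds of exactly one element, which is in the $\omega$-part and has at least $k$ predecessors, for every $k<\omega$.
\end{itemize}
This countable $L$-theory is finitely satisfiable in expansions of $\mn$. So it has a $J$-model $\mn'$. Let $\mm'_0\models\phi_0$ and $\mm'_1\models\phi_1$ be its two $\tau$-parts. By Example~\ref{jm}, $\mm'_i\cong\A_i(J)$ for countable $\tau$-towers $\A_i$.
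\medskip

\noindent{\bf Claim:} $\widehat{\mm'_0}$ and $\widehat{\mm'_1}$ are partially isomorphic.
\medskip

In the vocabulary of $\widehat\mn$ we have $\widehat{\mn'}\equiv\widehat\mn$. In particular $\widehat{\mm'_0}\equiv\widehat{\mm'_1}$, and $\widehat{\mn'}$ satisfies induction on its $\omega$-part for all formulas of this vocabulary. Let $Z'_{\bar n}$ be defined in $\widehat{\mn'}$ by the formula which defines $Z_{\bar n}$. It persists when $k$ is decreased, and for standard $k$ it still expresses agreement on the first $k$ formulas.

Suppose $\bar a$ in $\widehat{\mm'_0}$ and $\bar b$ in $\widehat{\mm'_1}$ have the same type. Let $a$ be a further element of $\widehat{\mm'_0}$, and let $\bar n$ be the sorts of $\bar aa$. For every standard $k$ we have $\exists b\,Z'_{\bar n}(k,\bar aa,\bar bb)$. The $\omega$-part is non-standard, so by overspill this holds for some non-standard $k$. For a witness $b$, the tuples $\bar aa$ and $\bar bb$ have the same type. The other direction is symmetric, and the Claim is proved.

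By the Claim and Lemma~\ref{compute}, the towers $\A_0\circ F\circ S_1$ and $\A_1\circ F\circ S_1$ are partially isomorphic. They are countable, so they are isomorphic. Evaluate them at $\kappa$. Since $F(S_1(\kappa))=F(1+\kappa)\cong J$, we get
$$\mm'_0\cong\A_0(J)\cong\A_1(J)\cong\mm'_1.$$
So $\phi_0$ and $\phi_1$ have a common model, a contradiction.
\end{proof}

\begin{corollary}[Lindstr\"om Theorem for $L^U$]\label{lind}
Every regular logic which contains $L^U$ and satisfies the Compactness Theorem and $\mathrm{LS}(J)$ is equivalent to $L^U$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{sep} to a sentence and its negation.
\end{proof}

Theorem~\ref{main} now follows from Proposition~\ref{reg}, Example~\ref{Q}, Corollary~\ref{cpt}, Theorem~\ref{craig} and Corollary~\ref{lind}.

The sentences $\exists\bar R\,\phi$ with $\phi\in L^U$ form a positive logic in the sense of \cite{SV}, to which Theorem~\ref{sep} applies. In the compact logics of \cite{SV} only first order sentences have a negation. In this compact extension of $\Sigma^1_1$, the sentences that have a negation are exactly those equivalent to sentences of $L^U$.

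\section{Two limitations}

In general ``maximal'' cannot be improved to ``strongest'', just as in \cite{SV05,SV}. Note that $J$ does not depend on $U$.

\begin{proposition}
If $U\ne U'$ are normal measures on $\kappa$, then no logic containing both $L^U$ and $L^{U'}$ satisfies $\mathrm{LS}(J)$.
\end{proposition}

\begin{proof}
Choose $X\in U\setminus U'$. Let $\mm$ consist of $\kappa$ and, disjointly, its closed unbounded subsets, with membership and with predicates for the two parts and for $X$. Let $\phi$ say that some element of sort $1$ is in $X$ and in the image of every closed unbounded set of sort $0$. By Lemma~\ref{crit}, $\mm$ satisfies $\phi$ in the sense of $L^U$ and $\neg\phi$ in the sense of $L^{U'}$. But by Lemma~\ref{compute} the two senses agree on every $J$-model, as $\A\circ F\circ S_1$ does not depend on the measure.
\end{proof}

Finally, the L\"owenheim-Skolem property we have used requires a large cardinal.

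\begin{proposition}\label{inacc}
Suppose $\lambda$ is an uncountable cardinal and $L(Q_\lambda)$ satisfies $\mathrm{LS}(F(\lambda))$. Then $\lambda$ is strongly inaccessible.
\end{proposition}

\begin{proof}
Let $\mm=\A(F(\lambda))$ with $\A$ countable. The \emph{orbit} of $a\in\A(n)$ is the set of all $a[s]$. If $a[s]=a[s']$ for some $s$ lying entirely below $s'$, then the orbit is a singleton, since any two finite sets lie below a third. We then call its element \emph{fixed}. Otherwise the orbit has size $\lambda$. There are only countably many fixed elements. A unary predicate $P$ is a union of orbits, and so is $R_b=\{x:R(x,b)\}$ for binary $R$ and fixed $b$. If such a union has size $<\lambda$, it consists of fixed elements.

Suppose $\lambda$ is singular. The sentence saying that $|P|<\lambda\le|M|$, and that the sets $R_b$, $b\in P$, have size $<\lambda$ and cover $M$, has a model. If $\mm$ satisfied it, all elements of $\mm$ would be fixed, which is impossible.

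Suppose $2^\mu\ge\lambda$ for some $\mu<\lambda$. The sentence saying that $|P|<\lambda\le|M|$, and that the sets $R_b$, $b\in P$, separate the points of $M$, has a model. If $\mm$ satisfied it, again all elements would be fixed.
\end{proof}

We do not know how far the measurable cardinal in Theorem~\ref{main} can be weakened.

\end{document}
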